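\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\PP}{\mathbb P}
\newcommand{\dif}{\partial}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Link}{\mathbf{Link}}
\newcommand{\Kh}{\mathrm{Kh}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}

\title{A functorial categorification of the HOMFLYPT polynomial\\ via roots of unity}
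\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We correct the $p$-differential on triply graded Khovanov--Rozansky homology in positive Hochschild degrees. The resulting invariant in the stable category of $p$-complexes is finite-dimensional and extends to a monoidal functor on all link cobordisms. It categorifies the Jones polynomial at a $2p$th root of unity and detects the unknot.

Letting $p$ tend to infinity, we obtain a finite-dimensional, triply graded, functorial link homology over $\C$, computed by Soergel sheaves on powers of the projective line. On knots, its Euler characteristic is equivalent to the two-variable HOMFLYPT polynomial.
\end{abstract}

\setcounter{tocdepth}{2}\tableofcontents

\section{Introduction}

\subsection{Motivation}

Most four-dimensional applications of Khovanov homology use its functoriality under link cobordisms. The $\gl_N$-homologies of Khovanov and Rozansky are also functorial \cite{KR1,ETW}. The triply graded homology \cite{KR2,KhHH}, which categorifies the two-variable HOMFLYPT polynomial, cannot be. A monoidal functor on link cobordisms assigns a Frobenius algebra to the unknot, whereas the triply graded homology of the unknot has infinite dimension.

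Roots of unity suggest a remedy. In characteristic $p$, triply graded homology carries a $p$-differential, and it becomes finite-dimensional in the stable category $\St$ of $p$-complexes. Qi and Sussan proposed this object as a candidate for a functorial theory \cite[Remark 4.18]{QS}. Qi, Robert, Sussan and Wagner constructed a colored relative, and they too point to functoriality as a reason for wanting finite dimension \cite[Section 1.2]{QRSW}.

We carry out this proposal for uncolored links. One change is needed: we add an explicit operator to the $p$-differential in positive Hochschild degrees (Definition \ref{def:dif}).

Let $\Link$ be the category of oriented links in $\mathbb R^3$ and oriented cobordisms in $\mathbb R^3\times[0,1]$ up to isotopy, with split union as its tensor product. Cobordisms may be disconnected and may have closed components. For a braid word $\beta$ with $n$ strands and writhe $w$, let $T_\beta$ be its Rouquier complex and $\widehat\beta$ its closure. We index Hochschild degree $j$ by
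\[ s=2j+w-n. \]

\begin{thmA}
Let $p$ be an odd prime. There is a monoidal functor $Z_p=(Z_p^s)_{s\in\Z}$ from $\Link$ to finitely supported families of finite-dimensional objects of $\St$, with the following properties.
\begin{enumerate}
\item $Z_p^s(\widehat\beta)$ is the image in $\St$ of the complex $\mathrm{HH}^j(T_\beta)[j]$ with the corrected $p$-differential.
\item A cobordism $\Sigma$ changes $s$ by $-\chi(\Sigma)$. The unknot is sent to the Frobenius algebra $\Fp[X]/(X^2)$.
\item The class $\sum_s q^s[Z_p^s(L)]$ is the Jones polynomial of $L$ at a $2p$th root of unity.
\item $Z_p(L)$ has at least $\dim\Kh(L;\Fp)$ non-free Jordan blocks. In particular, $Z_p$ detects the unknot.
\end{enumerate}
\end{thmA}

The polynomial in (3) does not detect the unknot, since it takes the same value on the torus knot $T(2,2p+1)$.

The theorem has a consequence in characteristic zero in which no root of unity appears. Triply graded homology is the cohomology of complexes of vector bundles on $\mathbb A^n$. We extend them to $\SL_2$-equivariant complexes $\cE^j(\cT_\beta)$ on $(\PP^1)^n$. Write $P(L)=\sum_sA^sP_s(q)$ for the HOMFLYPT polynomial, normalized so that the unknot has value $(A-A^{-1})/(q-q^{-1})$.

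\begin{thmB}
There is a monoidal functor $Z$ from $\Link$ to finite-dimensional bigraded representations of $\SL_2(\C)$ such that
\[ Z^{s,i}(\widehat\beta)\cong\mathbb H^{i+j}\bigl((\PP^1_\C)^n,\cE^j(\cT_\beta)\bigr). \]
A cobordism $\Sigma$ preserves $i$ and changes $s$ by $-\chi(\Sigma)$. The unknot is sent to $\C[X]/(X^2)$, and there is a spectral sequence from $Z(L)$ to $\Kh(L;\C)$. For a knot $K$,
\begin{equation}\label{eq:euler}
\sum_{s,i}(-1)^ia^s\,\mathrm{ch}_q\,Z^{s,i}(K)=\sum_s a^s(q^s-q^{-s})P_s(q).
\end{equation}
\end{thmB}

The third grading of $Z$ is the $\SL_2$-weight. Only odd $s$ occur for a knot, so \eqref{eq:euler} determines $P(K)$. As far as we know, $Z$ is the first categorification of the two-variable polynomial that is functorial under all link cobordisms.

The idea of the proof can be seen on the unknot. If $N\equiv2\pmod p$ and $\dif x=x^2$, then the $\gl_N$-homology $\Fp[x]/(x^N)$ is the sum of the span of $1,x^{N-1}$ and a free $p$-complex. So it stabilizes in $\St$ as $N$ grows, with the cobordism maps intact. For a general link, the corrected $p$-differential commutes with Rasmussen's differential $d_N$, and in $\St$ the latter disappears for large $N$ for degree reasons. Thus $Z_p$ is a limit of functorial theories.

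\subsection{Earlier work}

The $p$-differential comes from the Witt algebra action of Khovanov and Rozansky \cite{KRWitt}, within Khovanov's hopfological framework \cite{KhHopf}. The finite-dimensional homologies of \cite{Ca,QRS,RW2}, on which \cite{QRSW} is built, are obtained from triply graded homology by a different differential. We know of no functoriality theorem for them.

The derivation on foams in Section \ref{sec:foam} is a member of the family constructed in \cite{QRSW2} and applied to links in \cite{QRSW3}. Its compatibility with cobordisms, up to twists, is studied by Gu\'erin and Roz \cite{GR}. A functorial colored $\gl_2$-theory at prime roots of unity is constructed in \cite{QRSW4}. These theories all have fixed $N$. We reprove what we need, because we use an untwisted statement in the derived category. The argument with movie moves follows Bar-Natan \cite{BN}.

The differentials $d_N$, and the recovery of reduced triply graded homology from large $N$, are due to Rasmussen \cite{Ra}. The duality used in Proposition \ref{prop:res} appears in \cite{GHMN}. The use of $\mathfrak{sl}_2$-symmetry to extract something finite-dimensional from equivariant link homology was suggested in \cite{QRSW3}.

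\subsection{Perspectives and future work}

The values of $Z_p$ and $Z$ on links are explicit. Their values on cobordisms are limits along an ultrafilter, and we do not prove that they are independent of this choice. We also make no claim about the uncorrected $p$-differential, about $p=2$, or about colored links.

It would be interesting to construct the cobordism maps of $Z$ directly on $(\PP^1)^n$, and to decide whether they distinguish surfaces that Khovanov homology does not.

\subsection{Outline}

Section \ref{sec:back} fixes notation and states the results we quote. Section \ref{sec:foam} defines the $p$-differential on foams. Section \ref{sec:hh} corrects the $p$-differential on Hochschild cohomology and compares the two. Section \ref{sec:fun} lifts the functoriality of $\gl_N$-homology to $p$-complexes. The two limits are taken in Section \ref{sec:main}, and Section \ref{sec:ex} treats examples.

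\section{Background}\label{sec:back}

\subsection{On $p$-complexes}

Throughout, $p$ is an odd prime and $H=\Fp[\dif]/(\dif^p)$, with $\dif$ primitive of degree $2$. A \emph{$p$-complex} is a graded $H$-module of any dimension. We write $q$ for the upward grading shift. Every $p$-complex is a direct sum of Jordan blocks, and the blocks of dimension $p$ are the free ones.

The stable category $\St$ is the quotient by free modules. It is also the Verdier quotient of $D^b(H)$ by the bounded complexes of free modules \cite{Ri}, and the functor $D^b(H)\to\St$ is exact and monoidal. The number of non-free blocks of $M$ is
\[ b(M)=\dim(\ker\dif/\operatorname{im}\dif^{p-1})=\sum_d\dim\Hom_\St(q^d\Fp,M). \]
It is invariant under both shifts and subadditive in exact triangles. An object is isomorphic to a finite-dimensional one exactly when $b(M)<\infty$. The Grothendieck ring of such objects is $\Z[q^{\pm1}]/(1+q^2+\dots+q^{2p-2})$ \cite{KhHopf}.

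\begin{lem}\label{lem:finite}
Let $M$ be a $p$-complex.
\begin{enumerate}
\item If $M$ has a linear endomorphism $y$ with $[\dif,y]=-1$, then $M$ is free.
\item If $M$ is a finitely generated graded $\Fp[x_1,\dots,x_n]$-module and $[\dif,x_i]=x_i^2$ for all $i$, then $b(M)<\infty$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) If $\dif m=0$, then $\dif^{p-1}(y^{p-1}m)=(p-1)!\,m=-m$. Hence $b(M)=0$.

(2) The space $\ker\dif/\operatorname{im}\dif^{p-1}$ is a finitely generated $\Fp[x_1^p,\dots,x_n^p]$-module. It vanishes after inverting any $x_i^p$, by (1) with $y=1/x_i$. So it is finite-dimensional.
\end{proof}

\begin{lem}\label{lem:small}
Let $p>2D+1$. Consider the objects of $D^b(H)$ whose cohomology lies in $q$-degrees between $-D$ and $D$. Each is isomorphic to the sum of its shifted cohomology modules, and $D^b(H)\to\St$ is fully faithful on them.
\end{lem}
\begin{proof}
Let $M,M'$ be modules supported in these degrees, so that $\dif^{D+1}M=0$. In a projective cover of $M'$, every homogeneous element killed by $\dif^{D+1}$ has degree at least $2p-2-3D>D$. So $M$ has no nonzero map to this cover or to the first syzygy of $M'$. The syzygies of $M$ and $M'$ of order at least two lie in degrees at least $2p-D>D$.

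It follows that the map $\Ext^m_H(M,M')\to\Hom_\St(M,M'[m])$ is bijective for every $m$, and that both sides vanish unless $m\in\{0,1\}$. The obstructions to splitting a complex lie in groups $\Ext^m$ with $m\ge2$. Both claims follow.
\end{proof}

\subsection{Foams and $\gl_N$-homology}

We use the foams of Robert and Wagner \cite{RW1}. A coloring $c$ of a closed decorated $\gl_N$-foam $F$ assigns a subset of $\{1,\dots,N\}$ to each facet. The facets containing exactly one of $i,j$ form a closed surface $F_{ij}(c)$. The evaluation
\begin{equation}\label{eq:RW}
\langle F\rangle=\sum_c\pm\frac{P(F,c)}{\prod_{i<j}(X_i-X_j)^{\chi(F_{ij}(c))/2}}
\end{equation}
is a symmetric polynomial in $X_1,\dots,X_N$. Here $P(F,c)$ is the product of the decorations, evaluated at the colors of their facets.

We work non-equivariantly, keeping only the constant term of $\langle F\rangle$. The universal construction over a field $\Bbbk$ gives a state space $\cF_N(\Gamma)$ for each closed web $\Gamma\subset S^2$. Its graded dimension is the MOY evaluation of $\Gamma$. A circle of thickness one has state space $q^{1-N}\Bbbk[x]/(x^N)$, and the cap extracts the coefficient of $x^{N-1}$, up to sign.

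Webs in a disk will always have endpoints of thickness one. If there are $2r$ endpoints, bending foams gives
\[ \Hom(\Gamma,\Gamma')=q^{r(N-1)}\cF_N(\Gamma^*\cup\Gamma'), \]
where $\Gamma^*$ is the reflected web with reversed orientation.

Let $I$ be the web of two parallel arcs and $\Theta$ the dumbbell web. The positive and negative crossings are assigned the complexes
\begin{equation}\label{eq:cross}
q^{N-1}\bigl(q\Theta\xrightarrow{\ \mathrm{unzip}\ }\underline I\bigr),\qquad
q^{1-N}\bigl(\underline I\xrightarrow{\ \mathrm{zip}\ }q^{-1}\Theta\bigr),
\end{equation}
with the underlined term in degree zero. For a link diagram $D$ we obtain a complex $C_N(D)$, with Euler characteristic $P(q^N,q)$. For $N=2$ it computes Khovanov homology, up to grading conventions \cite{Bl,BHPW}.

\begin{fact}[\cite{ETW}; see also \cite{MWW}]\label{fact:ETW}
Over $\Z$, one can assign chain maps of tangle complexes to the Reidemeister and Morse moves so that all movie moves hold locally, up to homotopy. Reidemeister moves give homotopy equivalences of degree zero. Morse moves give the cup, cap and saddle foams, up to sign. A link cobordism $\Sigma$ induces a map of degree $(1-N)\chi(\Sigma)$.
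\end{fact}

\subsection{Soergel bimodules}

Let $\Bbbk$ be a field of characteristic other than $2$, or a ring $\Z[1/M]$ with $M$ even. Put $R=\Bbbk[x_1,\dots,x_n]$, with $\deg x_i=2$, and $B_i=R\otimes_{R^{s_i}}R$. Shifted tensor products of the $B_i$ are \emph{Bott--Samelson bimodules}.

More generally, a braid-like web $\Gamma$ has a singular Bott--Samelson bimodule $B_\Gamma$, generated as a ring by the symmetric polynomials on its edges. Multiplication by such a polynomial is called a \emph{dot}. The \emph{basic maps} are associativity, digon creation, digon removal, zip and unzip \cite[Section 3.3]{QRSW}. Each has a corresponding \emph{basic foam}.

\begin{fact}\label{fact:Phi}
\begin{enumerate}
\item Over $\mathbb Q$ there is a monoidal functor $\Phi$ from singular Bott--Samelson bimodules to $\gl_N$-foams. It sends $B_\Gamma$ to $\Gamma$, with $\Phi(q^{-1}B_i)=\Theta$. It sends dots to dots, and basic maps to basic foams up to sign \cite{MV,QR,RW2}.
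\item Over a field of characteristic other than $2$, the morphisms between Bott--Samelson bimodules are spanned by composites of dots and basic maps \cite{EK}.
\end{enumerate}
\end{fact}

By Lemma \ref{lem:free} below, the morphism spaces in (2) are free over $\Z[1/2]$ and commute with base change. So they are spanned by the same composites over $\Z[1/2]$. Foam spaces are torsion-free, so $\Phi$ is defined on Bott--Samelson bimodules over $\Z[1/2]$, and hence over $\Fp$.

The derivation $\dif x=x^2$ acts on every $B_\Gamma$. For a dot $f$ of degree two, $B_\Gamma^f$ denotes the twist in which $\dif(1)=f$. The Rouquier complex $T_\beta$ is the tensor product of the $\dif$-equivariant complexes
\[ T_i^+=\bigl(B_i\to\underline R\bigr),\qquad T_i^-=\bigl(\underline R\to q^{-2}B_i^{-x_i-x_{i+1}}\bigr). \]
The two maps send $1$ to $1$ and to $x_{i+1}\otimes1-1\otimes x_i$, respectively.

\begin{fact}[\cite{KRWitt}; {\cite[Theorem 4.1]{QRSW}}]\label{fact:braid}
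Two words for the same braid give isomorphic objects of the relative homotopy category. This is the homotopy category of $\dif$-equivariant complexes of bimodules, modulo those that are contractible after forgetting $\dif$.
\end{fact}

\section{The $p$-differential on foams}\label{sec:foam}

In this section $\Bbbk=\Fp$ and $N\equiv2\pmod p$.

Let $\sigma$ be an open stratum of a foam: a facet, a binding or a singular vertex. Near $\sigma$, a coloring divides $\{1,\dots,N\}$ into blocks $A_0,A_1,\dots,A_r$, with $r=1,2,3$ respectively. The block $A_0$ consists of the unused colors, and each other block is the color set of an adjacent facet. Let $e(A_l)$ be the dot given by the first elementary symmetric polynomial on that facet, and put
\[ \omega_\sigma=\sum_{l\ge1}(|A_0|-|A_l|)\,e(A_l). \]
For a facet of thickness one, $\omega_\sigma=(N-2)x=0$. This is why we require $N\equiv2$.

Edges and vertices of a boundary web take the weight of the adjacent facet or binding. With $\chi_c$ denoting compactly supported Euler characteristic, define
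\[ \tau(F)=\frac12\sum_{\sigma\text{ interior}}\chi_c(\sigma)\,\omega_\sigma+\frac14\sum_{\sigma\text{ in top or bottom}}\chi_c(\sigma)\,\omega_\sigma . \]
Define $\dif F$ by applying the derivation $x\mapsto x^2$ to the decorations of $F$ and subtracting $\tau(F)F$.

\begin{lem}\label{lem:foamdif}
The operator $\dif$ is well defined on morphism spaces of webs and satisfies $\dif^p=0$. It is a derivation for vertical and horizontal composition, and it commutes with bending. It kills undecorated foams whose facets all have thickness one. For $N=2$ it is zero.
\end{lem}
\begin{proof}
Additivity of $\chi_c$ makes $\tau$ additive under vertical composition. Horizontal composition and bending affect only strata of thickness one, which have weight zero. This gives the Leibniz rules for formal combinations of foams.

Let $F$ be closed. A stratum lies in $F_{ij}(c)$ exactly when $i$ and $j$ belong to different blocks. The sum of $X_i+X_j$ over such pairs is $\sum_{l\geq0}(N-|A_l|)e(A_l)$. This differs from $\omega_\sigma$ by a multiple of $X_1+\dots+X_N$ that is independent of $c$. Hence, in every coloring,
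\begin{equation}\label{eq:tau}
\tau(F)=\tfrac12\sum_{i<j}\chi(F_{ij}(c))(X_i+X_j)+\lambda(X_1+\dots+X_N),
\end{equation}
with $\lambda$ independent of $c$. Set $\dif X_i=X_i^2$, so that $\dif(X_i-X_j)=(X_i+X_j)(X_i-X_j)$. Then \eqref{eq:RW} gives
\[ \langle\dif F\rangle=\dif\langle F\rangle-\lambda(X_1+\dots+X_N)\langle F\rangle, \]
which has zero constant term. By the Leibniz rule, $\dif$ preserves the relations of the universal construction.

On the decorations of a fixed foam, $\dif$ is a sum of commuting operators $x^2\frac{d}{dx}+\gamma x$ with $\gamma\in\Fp$. The $p$th power of such an operator multiplies $x^l$ by $(l+\gamma)\cdots(l+\gamma+p-1)x^p=0$. So $\dif^p=0$.

For $N=2$, we have $x^2=0$ on thin facets, and all decorations of positive degree vanish on thick facets. A binding has weight $-(x_1+x_2)=0$. So $\dif=0$.
\end{proof}

For a vertex whose thinner edges carry alphabets $A$ and $A'$, put $\nu=|A'|e(A)+|A|e(A')$. This is the sum of $x+x'$ over $x\in A$ and $x'\in A'$. Give $B_\Gamma$ its \emph{balanced twist} $-\frac14\sum_v\nu_v$, summed over the vertices of $\Gamma$.

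\begin{lem}\label{lem:basic}
Let $f$ be a basic foam between closed webs, or a basic map between bimodules with balanced twists. In both cases,
\[ \dif f=\begin{cases}0&\text{for associativity},\\ -\frac12\nu f&\text{for digon creation and removal},\\ +\frac12\nu f&\text{for zip and unzip},\end{cases} \]
where $\nu$ is taken at the two vertices that are created or removed.
\end{lem}
\begin{proof}
For a foam between closed webs, \eqref{eq:tau} still holds, since the $F_{ij}$ are bounded by circles. For associativity, all $F_{ij}$ are unions of annuli. In the other cases the same is true unless $i$ and $j$ lie in $A$ and $A'$ respectively, or the reverse. For those pairs, $\chi(F_{ij})=1$ for a digon foam and $\chi(F_{ij})=-1$ for a zip or unzip. This proves the formulas for foams.

For untwisted bimodules, associativity, digon creation and unzip commute with $\dif$. Digon removal has $\dif f=-\nu f$, and zip has $\dif f=\nu f$ \cite[Section 3.3]{QRSW}. The balanced twists add $-\nu/2$ when two vertices are created and $+\nu/2$ when two are removed. They add nothing for associativity.
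\end{proof}

Let $e$ be the first elementary symmetric polynomial on the thick edge of $\Theta$. For the zip and unzip in \eqref{eq:cross}, counting strata gives $\tau=-e/2+(N-2)e/4=-e/2$.

We twist $\Theta$ by $t=e/2$ in a positive crossing and by $t=-e/2$ in a negative one. On morphisms from a web twisted by $t$ to a web twisted by $t'$, the operator is $f\mapsto\dif f+t'f-ft$. It is $p$-nilpotent by the same calculation as before, and it kills the differentials in \eqref{eq:cross}.

Thus $C_N(D)$, and the morphism complex $\Hom^\bullet(T,T')$ of two tangle diagrams, are bounded complexes of $p$-complexes. Bending gives an $H$-linear isomorphism
\begin{equation}\label{eq:bend}
\Hom^\bullet(T,T')\cong q^{r(N-1)}C_N(T^*\cup T').
\end{equation}
The balanced twist of $B_i$ is $-e/2$. Adding the crossing twists therefore gives exactly the twists in $T_i^\pm$.

\section{Hochschild cohomology and the corrected differential}\label{sec:hh}

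Write $E^j(B)=\mathrm{HH}^j(B)=\Ext^j_{R\otimes R}(R,B)$. This is the cohomology of the Koszul complex
\[ B\otimes\Lambda(\theta_1,\dots,\theta_n),\qquad\text{with differential }\sum_i(x_i-x_i')\theta_i, \]
where $x_i$ and $x_i'$ are the left and right actions. We give $\theta_i$ the $q$-degree $2$, which shifts the natural grading of $E^j$ by $4j$.

\subsection{Freeness}

The following is well known in characteristic zero \cite{KhHH,Ra}. We include a proof that works over $\Bbbk$.

\begin{lem}\label{lem:free}
Let $B$ be a Bott--Samelson bimodule. Each $E^j(B)$ is a free graded $R$-module of finite rank, and its formation commutes with base change. If $\Bbbk$ is a field and $\Gamma=\Phi(B)$, then
\begin{equation}\label{eq:MOY}
\dim_q\cF_N(\widehat\Gamma)=\sum_j(-1)^jq^{(N-1)(2j-n)}\dim_qE^j(B).
\end{equation}
\end{lem}
\begin{proof}
We use induction on $n$, following Jones \cite{Jo}. Up to shifts, we have $B_iB_k\cong B_kB_i$ for $|i-k|>1$, and
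\[ B_iB_i\cong B_i\oplus B_i,\qquad B_iB_{i-1}B_i\oplus B_{i-1}\cong B_{i-1}B_iB_{i-1}\oplus B_i. \]
By induction, a word lying between two consecutive factors $B_{n-1}$ can be replaced by words containing $B_{n-2}$ at most once. The relations then remove one of the two factors. So $B$ is a summand of a sum of words containing $B_{n-1}$ at most once, and its class is a linear combination of the classes of such words.

Cyclic rotation of a word does not change $E^*$ as an $R^{S_n}$-module. A finite graded $R$-module is free over $R$ exactly when it is free over $R^{S_n}$, since both conditions say that it is maximal Cohen--Macaulay. It remains to treat $B'[x_n]$ and $B'[x_n]B_{n-1}$, where $B'$ has $n-1$ strands.

Clearly $E^*(B'[x_n])=E^*(B')[x_n]\otimes\Lambda(\theta_n)$. For the second case write $x=x_{n-1}$ and $y=x_n$. Eliminating $y'=x+y-x'$ presents $B_{n-1}$ by the single relation $(x-x')(y-x')$, and $y-y'=x'-x$. The Koszul complex on these two elements is isomorphic to the one on $0$ and $x'-x$. Therefore
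\[ E^*(B'[x_n]B_{n-1})\cong q^2E^*(B')[x_n]\otimes\Lambda(\eta), \]
where $\eta$ has Hochschild degree $1$ and $q$-degree $0$. This proves freeness, and compatibility with base change follows.

The two formulas multiply the right side of \eqref{eq:MOY} by $[N]$ and by $[N-1]$, respectively, once $B_{n-1}$ is shifted by $q^{-1}$. These are the MOY rules for closing a strand. Both sides of \eqref{eq:MOY} also respect the three relations and cyclic rotation, so they agree.
\end{proof}

\subsection{Operators on Hochschild cohomology}

Let $\mathbb K$ be the fraction field of $R$. Over $\mathbb K$, the bimodule $B$ splits into graph bimodules $R_\pi$ with $\pi\in S_n$, and only $\pi=1$ contributes to $E^*$. Multiplication by the $\theta_i$ therefore identifies $E^*(B)$ with a lattice
\begin{equation}\label{eq:lattice}
E^*(B)\subset E^0(B)\otimes_R\mathbb K\otimes\Lambda(\theta_1,\dots,\theta_n).
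\end{equation}

\begin{lem}\label{lem:lattice}
Let $0\neq g\in\Bbbk[x]$, $u\in\Bbbk[x][1/g]$ and $G=\prod_ig(x_i)$. The following $\mathbb K$-linear operators on the exterior algebra preserve $E^*(B)[1/G]$:
\begin{itemize}
\item the odd derivation $\iota_u\colon\theta_i\mapsto u(x_i)$;
\item the even derivation $J_u\colon\theta_i\mapsto u(x_i)\theta_i$;
\item the automorphism $\theta_i\mapsto u(x_i)\theta_i$, when $u$ is a unit.
\end{itemize}
They commute with the maps induced by bimodule homomorphisms.
\end{lem}
\begin{proof}
The last assertion holds because homomorphisms act only on the first factor in \eqref{eq:lattice}. Since the lattice is free, it is enough to check the others at each height one prime $\mathfrak p$ of $R[1/G]$.

For a transposition $\rho=(a\,b)$, the bimodule $B_\rho=R\otimes_{R^\rho}R$ splits at $\mathfrak p$ into $R\oplus R_\rho$, unless $\mathfrak p=(x_a-x_b)$. If $\mathfrak p$ is not of this form for any $\rho$, then $B_{\mathfrak p}$ is a sum of graph bimodules. In that case the lattice is $E^0(B)_{\mathfrak p}\otimes\Lambda(\theta)$, which is preserved.

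Suppose $\mathfrak p=(x_a-x_b)$. We have $R_\pi B_{\rho'}\cong B_{\pi\rho'\pi^{-1}}R_\pi$ and $B_\rho B_\rho\cong B_\rho\oplus B_\rho$. Induction on the length of the word shows that $B_{\mathfrak p}$ is a sum of localizations of bimodules $R_\pi$ and $B_\rho R_\pi$. Those with $\pi\notin\{1,\rho\}$ have $E^*=0$ at $\mathfrak p$. The module $E^*(R_\rho)$ is torsion, so it cannot contribute, and $B_\rho R_\rho\cong B_\rho$. Only $R$ and $B_\rho$ remain, and the case of $R$ is clear.

For $B_\rho$, put $z=x_a-x_b$. Apart from diagonal variables, $B_\rho$ is $\Bbbk[z,z']/(z^2-z'^2)$. The kernel of $z-z'$ is generated by $\delta=z+z'$, and its cokernel is generated by $1$, on which $\delta$ acts as $2z$. So the lattice is $\delta$ times the exterior algebra over $R$ on the $\theta_l$ with $l\ne b$ and on
\begin{equation}\label{eq:eta}
\eta=\frac{\theta_a-\theta_b}{x_a-x_b}.
\end{equation}
Put $v=(u(x_a)-u(x_b))/(x_a-x_b)$, an element of $R[1/G]$. Then $\iota_u\eta=v$, and the other two operators send $\eta$ to $u(x_b)\eta+v\theta_a$. So all three preserve the lattice.
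\end{proof}

Let $B$ carry a twisted action of $\dif$. This extends to the Koszul complex by $\theta_i\mapsto-(x_i+x_i')\theta_i$, and gives an operator $\dif_0$ on $E^*(B)$. Up to an overall twist coming from Poincar\'e duality, $\dif_0$ is the $p$-differential on Hochschild homology used in \cite{QS,QRSW}.

\begin{defn}\label{def:dif}
The \emph{corrected $p$-differential} and \emph{Rasmussen's differential} on $E^*(B)$ are
\[ \dif=\dif_0+4J_x,\qquad d_N=\iota_{x^N}. \]
Over $\Fp$, we write $Z_p^s(\beta)$ for the image of $E^j(T_\beta)[j]$ in $\St$, where $s=2j+w-n$.
\end{defn}

In the description \eqref{eq:lattice}, $\dif$ is the derivation that extends the given action on $E^0(B)$ by
\[ \dif\theta_i=2x_i\theta_i . \]
Thus $\dif^p\theta_i=(p+1)!\,x_i^p\theta_i$, so $\dif^p=0$ over $\Fp$. By Lemma \ref{lem:finite}, each $Z_p^s(\beta)$ is isomorphic to a finite-dimensional object.

The commutator $[\dif,d_N]$ is the $\mathbb K$-linear derivation $\theta_i\mapsto(N-2)x_i^{N+1}$. Hence \emph{$\dif$ and $d_N$ commute when $N\equiv2\pmod p$}.

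\subsection{Comparison with foams}

Let $\Bbbk$ be a field and $\Gamma=\Phi(B)$. An element $\varphi\in E^0(B)=\Hom(R,B)$ gives a foam $\Phi(\varphi)$. Close it around the annulus and apply it to $n$ nested cups. This defines a map
\[ \alpha\colon q^{-n(N-1)}E^0(B)\to\cF_N(\widehat\Gamma), \]
natural in $B$.

\begin{prop}\label{prop:res}
For $N\ge2$, the sequence
\[ 0\to E^n(B)\xrightarrow{d_N}\cdots\xrightarrow{d_N}E^0(B)\xrightarrow{\ \alpha\ }\cF_N(\widehat\Gamma)\to0 \]
is exact. If $\Bbbk=\Fp$ and $N\equiv2\pmod p$, it is $H$-linear for corresponding twists of $B$ and $\Gamma$.
\end{prop}
\begin{proof}
Since $[d_N,\theta_i]=x_i^N$, the homology of $(E^*(B),d_N)$ has finite length. This is a complex of free $R$-modules of length $n$, so it is exact in positive degrees by the acyclicity lemma \cite{PS}. The map $d_N$ has $q$-degree $2N-2$. By \eqref{eq:MOY},
\[ \dim E^0(B)/d_NE^1(B)=\dim\cF_N(\widehat\Gamma). \]
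It is therefore enough to show that $\ker\alpha\subset d_NE^1(B)$.

Let $B^\vee$ be the dual of $B$ as a right $R$-module. It is again a Bott--Samelson bimodule, and $E^0(B^\vee)=\Hom(B,R)$. Evaluation and the wedge product pair the two Koszul complexes into $R\otimes\Lambda(\theta)$, and induce
\[ \mu\colon E^*(B^\vee)\otimes_RE^*(B)\to R\otimes\Lambda(\theta). \]
On $E^0\otimes E^0$ this is composition. Over $\mathbb K$ it is composition tensored with the wedge product, so $d_N$ satisfies the Leibniz rule for $\mu$.

The coefficient of $\theta_1\cdots\theta_n$ is a perfect pairing between the two Koszul complexes. Their cohomology is free, so the induced pairing is perfect too. It gives an isomorphism of complexes
\begin{equation}\label{eq:dual}
(E^*(B),d_N)\cong\Hom_R\bigl((E^*(B^\vee),d_N),R[n]\bigr).
\end{equation}

Now suppose $\alpha(\varphi)=0$, and let $\psi\in\Hom(B,R)$. Compose $\alpha(\varphi)$ with the closure of $\Phi(\psi)$ and with $n$ caps. The result is $n$ spheres decorated by the polynomial $\psi\varphi$. So the coefficient of $(x_1\cdots x_n)^{N-1}$ in $\psi\varphi$ vanishes. As $\psi$ may be multiplied by any polynomial, we get $\psi\varphi\in(x_1^N,\dots,x_n^N)$ for every $\psi$.

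The complex $(R\otimes\Lambda(\theta),d_N)$ resolves $R/(x_1^N,\dots,x_n^N)$. The chain map $\mu(-,\varphi)$ goes from a free complex to this resolution and is zero on $H_0$. It is therefore null-homotopic, and so is its composite with the projection to the top term $R[n]$. By \eqref{eq:dual}, $\varphi\in d_NE^1(B)$.

Finally, $\varphi$ is a linear combination of composites of dots and basic maps. Lemma \ref{lem:basic} shows that $\dif$ acts on such composites by the same formula for bimodules and for foams. The cups are killed by $\dif$. Hence $\alpha$ is $H$-linear.
\end{proof}

Applying the proposition to each term of $T_\beta$ gives the following.

\begin{cor}\label{cor:filt}
For $N\equiv2\pmod p$, the object $C_N(\widehat\beta)$ of $\St$ is an iterated extension of the objects $q^{(N-1)s}Z_p^s(\beta)$.
\end{cor}

\section{Functoriality for fixed $N$}\label{sec:fun}

We continue with $\Bbbk=\Fp$ and $N\equiv2\pmod p$.

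\begin{lem}\label{lem:Rclosed}
Each map assigned to a Reidemeister or Morse move $T\to T'$ has a class in $H^0\Hom^\bullet(T,T')$ that is killed by $\dif$.
\end{lem}
\begin{proof}
For Morse moves this follows from Lemma \ref{lem:foamdif}.

For a Reidemeister move on $r$ strands, $D=T^*\cup T'$ is a diagram of the $r$-component unlink. By \eqref{eq:bend}, the move corresponds to a class $v$ spanning the lowest $q$-degree of the cohomology of $C_N(D)$. We must show that $\dif v=0$. This depends only on $D$ as a diagram in $S^2$.

If $r=1$, then $D$ is the closure of $\sigma_1^{\pm1}$, and the degree zero term of $C_N(D)$ is a shift of $\Fp[x_1,x_2]/(x_1^N,x_2^N)$. For the positive crossing, $v$ is represented by $1$. For the negative crossing, the cohomology is the kernel of the zip. This kernel has dimension $N$ and is annihilated by $x_1-x_2$. So it is the whole annihilator of $x_1-x_2$, and $v=\sum_lx_1^lx_2^{N-1-l}$. Then
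\[ \dif v=(N-2)\sum_{l=1}^{N-1}x_1^lx_2^{N-l}=0. \]

If $r=2$ or $3$, then $D$ is an arrangement of $r$ great circles in general position, lying at distinct heights. Whatever their orientations, the normal vectors of the circles are linearly independent. So there is an axis around which all the circles wind positively. Hence $D$ is the closure of a word $\beta$ representing the trivial braid on $r$ strands.

The cohomology of $\Hom(R,-)$, with its action of $\dif$, is a functor on the relative homotopy category. By Fact \ref{fact:braid}, there is thus a homotopy equivalence $\varphi\colon R\to T_\beta$ of degree zero whose class is killed by $\dif$. Since $\Phi(\varphi)$ is a homotopy equivalence, $\alpha(\varphi)$ is a nonzero multiple of $v$. The $H$-linearity of $\alpha$ gives $\dif v=0$.
\end{proof}

\begin{thm}\label{thm:fixedN}
For $N\equiv2\pmod p$, the complexes $C_N$ extend to a monoidal functor $\Link\to D^b(H)$. A cobordism $\Sigma$ acts with $q$-degree $(1-N)\chi(\Sigma)$.
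\end{thm}
\begin{proof}
For tangle diagrams with the same boundary, put
\[ \mathcal D(T,T')=\bigoplus_d\Hom_{D^b(H)}\bigl(q^d\Fp,\Hom^\bullet(T,T')\bigr). \]
Vertical and planar composition are $H$-linear chain maps between tensor products of morphism complexes. They therefore induce compositions on $\mathcal D$, and these satisfy the interchange law because $H$ is cocommutative. Forgetting the action of $H$ gives maps
\[ \mathcal D(T,T')\to H^0\Hom^\bullet(T,T') \]
that respect both compositions.

Suppose $T^*\cup T'$ is an unlink. Then $\Hom^\bullet(T,T')$ has cohomology only in degree zero, so it is isomorphic to that cohomology in $D^b(H)$. In this case the forgetful map is injective, with image the kernel of $\dif$.

This applies to each Reidemeister and Morse move. By Lemma \ref{lem:Rclosed}, the maps of Fact \ref{fact:ETW} lift uniquely to $\mathcal D$.

It applies also to the first and last frames $T,T'$ of each of the fifteen movie moves \cite{CS,BN}. Indeed, in each move the cobordism is a union of standard disks, whose boundary $T^*\cup T'$ is an unlink. The two sides of the move agree after forgetting $H$, so they agree in $\mathcal D(T,T')$. By planar composition they agree inside any larger diagram. Distant moves commute by the interchange law, and planar isotopies act $H$-linearly.

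Thus each link cobordism gives a well-defined element of $\mathcal D(D,D')$. Evaluation turns it into a morphism $C_N(D)\to C_N(D')$ in $D^b(H)$, compatibly with composition. Split unions of diagrams and of movies give tensor products.
\end{proof}

\section{Main theorems}\label{sec:main}

\subsection{The limit in $N$}

\begin{proof}[Proof of Theorem A]
Let $\St^\Z$ be the category of finitely supported families $Y=(Y^s)$ of finite-dimensional objects of $\St$, with the usual graded tensor product. For $N\equiv2\pmod p$, consider the monoidal functor
\[ S_N\colon\St^\Z\to\St,\qquad S_N(Y)=\bigoplus_sq^{(N-1)s}Y^s. \]
For finite-dimensional modules $M$ and $M'$, we have $\Hom_\St(M,q^dM')=0$ when $|d|$ is large. This has two consequences.

First, for any fixed $Y$ and $Y'$, the functor $S_N$ is bijective on $\Hom(Y,Y')$ for all large $N$. Second, all the connecting maps in Corollary \ref{cor:filt} vanish for large $N$. So
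\begin{equation}\label{eq:stab}
C_N(\widehat\beta)\cong S_N(Z_p(\beta))\quad\text{in $\St$, for all large }N\equiv2\pmod p.
\end{equation}

For each link $L$, choose a braid $\beta_L$ whose closure is isotopic to $L$, and put $Z_p(L)=Z_p(\beta_L)$. Using Theorem \ref{thm:fixedN} and \eqref{eq:stab}, choose isomorphisms $S_N(Z_p(L))\cong C_N(L)$ for all large $N$. If $\beta$ is another braid with closure $L$, then $S_N(Z_p(\beta))\cong S_N(Z_p(L))$ for large $N$. Hence $Z_p(\beta)\cong Z_p(L)$, which is (1).

Let $\Sigma\colon L\to L'$ be a cobordism. For each large $N$, the morphism $C_N(\Sigma)$ comes from a unique family of morphisms
\[ Z_{p,N}(\Sigma)\colon Z_p^s(L)\to Z_p^{s-\chi(\Sigma)}(L'). \]
These families lie in a \emph{finite set} that does not depend on $N$. Fix a nonprincipal ultrafilter on the integers $N\ge2$ congruent to $2$ modulo $p$. Let $Z_p(\Sigma)$ be the value that $Z_{p,N}(\Sigma)$ takes on a member of the ultrafilter. Define the unit isomorphism and the isomorphisms $Z_p(L)\otimes Z_p(L')\cong Z_p(L\sqcup L')$ in the same way.

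Each axiom of a monoidal functor involves finitely many links and cobordisms. It holds for all large $N$ by Theorem \ref{thm:fixedN}, so it holds in the limit.

For the unknot, $\Fp[x]/(x^N)$ is the direct sum of the span of $1,x^{N-1}$ and the free module spanned by $x,\dots,x^{N-2}$. The first summand is the Frobenius algebra $\Fp[X]/(X^2)$, with $1$ in degree $s=-1$ and $X$ in degree $s=1$. This proves (2).

For (3) and (4), apply Corollary \ref{cor:filt} with $N=2$. It expresses $C_2(L)$ as an iterated extension of the objects $q^sZ_p^s(L)$, which gives (3). By Lemma \ref{lem:foamdif}, $\dif$ acts by zero on $C_2(L)$; the crossing twists vanish as well. So $C_2(L)$ is a direct sum of shifts of $\Fp$, one for each basis vector of $\Kh(L;\Fp)$. Subadditivity of $b$ gives
\[ \sum_sb(Z_p^s(L))\ge\dim\Kh(L;\Fp). \]
The left side is $2$ for the unknot. For every other knot the right side exceeds $2$, by Kronheimer and Mrowka \cite{KM} and the universal coefficient theorem.
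\end{proof}

\subsection{Soergel sheaves on the projective line}

Let $\mathsf X=(\PP^1)^n$, over $\Z[1/M]$ with $M=2\cdot n!$. The points $\infty,0,1,\dots,n-1$ are distinct in every fiber. So $\mathsf X$ is covered by the corresponding charts $(\PP^1\setminus\{c\})^n\cong\mathbb A^n$.

Let $\cO_\Delta$ and $\cB_i$ be the structure sheaves of the diagonal and of $\mathsf X\times_{\mathsf X/s_i}\mathsf X$ in $\mathsf X\times\mathsf X$. Write $\cO(1,1)$ for the product of the pullbacks of $\cO(1)$ from the factors $i$ and $i+1$. The largest subsheaf of $\cB_i$ supported on the diagonal is $\cO_\Delta(-1,-1)$. This gives $\SL_2$-equivariant complexes
\[ \cT_i^+=(\cB_i\to\underline{\cO_\Delta}),\qquad\cT_i^-=(\underline{\cO_\Delta}\to\cB_i(1,1)). \]
Define $\cT_\beta$ by convolution. On each chart, its terms are Bott--Samelson bimodules.

Let $\cB$ be a term of $\cT_\beta$. By Lemma \ref{lem:free}, $\mathcal Ext^j(\cO_\Delta,\cB)$ is a vector bundle on $\mathsf X$. By \eqref{eq:lattice}, it is a lattice in the rational sections of
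\[ \mathcal Hom(\cO_\Delta,\cB)\otimes\Lambda^j(\mathsf T_1\oplus\dots\oplus\mathsf T_n), \]
where $\mathsf T_i$ is the tangent bundle of the $i$th factor.

Let $\Omega$ be the cotangent bundle of $\PP^1$. A trivialization of $\Omega^{\otimes2}$ on an open set $U\subset\PP^1$ identifies each $\mathsf T_i$ with $\Omega_i$ over $U^n$. It carries our lattice to one in the rational sections of
\[ \mathcal Hom(\cO_\Delta,\cB)\otimes\Lambda^j(\Omega_1\oplus\dots\oplus\Omega_n). \]
Two trivializations differ by a unit $u(x)$, so by Lemma \ref{lem:lattice} they give the same lattice. These lattices therefore glue to a vector bundle $\cE^j(\cB)$ on $\mathsf X$. The construction is natural in $\cB$ and intrinsic to $\PP^1$, so $\cE^j(\cT_\beta)$ is an $\SL_2$-equivariant complex of vector bundles.

The raising operator of $\mathfrak{sl}_2$ is the vector field $x^2\frac d{dx}$. It acts on the sections of $\cO(d)$ over $\mathbb A^1$ by $\dif(1)=-dx$, and on forms by $\dif(dx)=2x\,dx$. Identifying $\theta_i$ with $dx_i$, we obtain
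\begin{equation}\label{eq:affine}
\Gamma(\mathbb A^n,\cE^j(\cT_\beta))=E^j(T_\beta).
\end{equation}
Here the weight grading is the $q$-grading, and the raising operator is the corrected differential.

\begin{lem}\label{lem:local}
If $p\nmid M$, then $Z_p^s(\beta)\cong R\Gamma(\mathsf X_{\Fp},\cE^j(\cT_\beta))[j]$ in $\St$.
\end{lem}
\begin{proof}
Compute $R\Gamma$ with the product of the \v Cech complexes for the cover of $\PP^1$ by $\PP^1\setminus\{\infty\}$ and $\PP^1\setminus\{0\}$. Its terms are $p$-complexes, and it surjects onto \eqref{eq:affine}. On each open set contributing to the kernel, some $1/x_i$ is regular. Since $\dif(1/x_i)=-1$, Lemma \ref{lem:finite} shows that the kernel is a bounded complex of free modules.
\end{proof}

\subsection{The limit in $p$}

\begin{proof}[Proof of Theorem B]
Put $Y^{s,i}(\beta)=\mathbb H^{i+j}(\mathsf X,\cE^j(\cT_\beta))$. These groups are finitely generated over $\Z[1/M]$. After enlarging $M$, they are free and commute with base change. Their weights are bounded independently of $p$. Lemmas \ref{lem:local} and \ref{lem:small} give
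\[ Z_p^s(\beta)\cong\bigoplus_i\bigl(Y^{s,i}(\beta)\otimes\Fp\bigr)[-i]\qquad\text{for all large }p. \]
Fix such isomorphisms for the braids $\beta_L$, and write $Y(L)=Y(\beta_L)$.

Let $\Sigma\colon L\to L'$ be a cobordism. For large $p$, Lemma \ref{lem:small} lifts $Z_p(\Sigma)$ uniquely to $D^b(H)$. Taking cohomology gives maps
\[ Y^{s,i}(L)\otimes\Fp\to Y^{s-\chi(\Sigma),i}(L')\otimes\Fp \]
that preserve weights and commute with $\dif$. The monoidal structure isomorphisms lift in the same way. By uniqueness of lifts and the K\"unneth formula, each axiom of a monoidal functor holds for all large $p$.

Take the ultraproduct over the primes, along a nonprincipal ultrafilter. We get a monoidal functor $L\mapsto Y(L)\otimes\mathbb F$, where $\mathbb F$ is the ultraproduct of the fields $\Fp$. This field has characteristic zero and the cardinality of the continuum, so it embeds in $\C$. Let $Z$ be the functor obtained by extending scalars.

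All maps of $Z$ preserve weights and commute with the raising operator. In a finite-dimensional representation of $\SL_2(\C)$, a vector of weight zero killed by the raising operator is invariant. So these maps are $\SL_2$-equivariant.

If $\beta$ is any braid with closure $L$, then Theorem A and Lemma \ref{lem:small} show that $Y^{s,i}(\beta)$ and $Y^{s,i}(L)$ have the same character. They are therefore isomorphic representations over $\C$. The value on the unknot is inherited from Theorem A.

\emph{The spectral sequence.} By Lemma \ref{lem:lattice}, contraction with the global vector field $x^2\frac d{dx}$ defines maps $\cE^j\to\cE^{j-1}$ extending $d_2$. For each term of $\cT_\beta$, the resulting complex is exact away from the point $(0,\dots,0)$. Indeed, where the $i$th vector field is nonzero, wedging with the dual form is a contracting homotopy. By Proposition \ref{prop:res}, the total hypercohomology is the cohomology of $C_2(L)$. Filtering by $j$ gives a spectral sequence from $Z(L)$ to $\Kh(L;\C)$.

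\emph{The Euler characteristic.} Suppose that $\widehat\beta$ is a knot. Sliding dots along the strands shows that each $x_i-x_k$ acts by zero on the cohomology of $E^j(T_\beta)$ \cite{Ra}. By equivariance, the cohomology sheaves of $\cE^j(\cT_\beta)$ are pushed forward from the small diagonal $\PP^1$. There they are homogeneous vector bundles.

For such a bundle, let $f(q)$ be the character of its sections over $\mathbb A^1$, regarded as a rational function. By Weyl's character formula, its equivariant Euler characteristic is $f(q)+f(q^{-1})$. Summed over all degrees with the weights $(-1)^ia^s$, the functions $f$ give $P(aq,q)$, by \eqref{eq:MOY} for all $N$. So the left side of \eqref{eq:euler} equals
\[ P(aq,q)+P(aq^{-1},q^{-1}). \]
For a knot, $P(A,q^{-1})=-P(A,q)$, and \eqref{eq:euler} follows.
\end{proof}

\section{Examples: the Hopf link and the trefoil}\label{sec:ex}

Write $S^l$ for the irreducible representation of $\SL_2(\C)$ of dimension $l+1$. For $n=2$, the basis \eqref{eq:eta} gives $\cE^0(\cB_1)=\cO(-1,-1)$, $\cE^2(\cB_1)=\cO(-2,-2)$, and an exact sequence
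\[ 0\to\cO(-3,-1)\to\cE^1(\cB_1)\to\cO(0,-2)\to0. \]
The maps $\cE^j(\cB_1)\to\cE^j(\cO_\Delta)$ are injective. Their cokernels, for $j=0,1,2$, are $\cO$, $\Omega$ and $0$ on the diagonal. So the closure of $\sigma_1$ has homology $H^0(\PP^1,\cO)\oplus H^1(\PP^1,\Omega)$, as an unknot must.

For the Hopf link, $\cE^j(\cT_{\sigma_1^2})$ is an extension of $\cE^j(\cB_1)(-1,-1)[2]$ by $\cE^j(\cT_{\sigma_1})$. The bundles $\cE^j(\cB_1)(-1,-1)$ have cohomology only in degree two, equal to $S^0$, $S^2$ and $S^2\oplus S^0$ for $j=0,1,2$. The only possible connecting map goes from $S^2$ to $S^0$, so it vanishes. The nonzero groups are
\[ Z^{0,0}=S^0\oplus S^0,\qquad Z^{2,0}=S^0,\qquad Z^{2,-1}=S^2,\qquad Z^{4,-2}=S^2\oplus S^0. \]
The total dimension is $10$, against $4$ for Khovanov homology.

For the trefoil $\widehat{\sigma_1^3}$, formula \eqref{eq:euler} gives
\[ a\,([1]-[3])+a^3([1]+[3]+[5])-a^5[5]. \]
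Its homology therefore has dimension at least $18$. Setting $a=q$ recovers the Jones polynomial $q+q^3+q^5-q^9$. So $Z$ has the same Frobenius algebra as Khovanov homology but is a different theory, already on alternating knots.

\begin{thebibliography}{QRSW4}

\bibitem[BN]{BN} D.~Bar-Natan, Khovanov's homology for tangles and cobordisms, \emph{Geom. Topol.} 9 (2005).

\bibitem[BHPW]{BHPW} A.~Beliakova, M.~Hogancamp, K.~Putyra and S.~Wehrli, On the functoriality of $\mathfrak{sl}_2$ tangle homology, \emph{Algebr. Geom. Topol.} 23 (2023).

\bibitem[Bl]{Bl} C.~Blanchet, An oriented model for Khovanov homology, \emph{J. Knot Theory Ramifications} 19 (2010).

\bibitem[CS]{CS} J.~S.~Carter and M.~Saito, Reidemeister moves for surface isotopies and their interpretation as moves to movies, \emph{J. Knot Theory Ramifications} 2 (1993).

\bibitem[Ca]{Ca} S.~Cautis, Remarks on coloured triply graded link invariants, \emph{Algebr. Geom. Topol.} 17 (2017).

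\bibitem[ETW]{ETW} M.~Ehrig, D.~Tubbenhauer and P.~Wedrich, Functoriality of colored link homologies, \emph{Proc. Lond. Math. Soc.} 117 (2018).

\bibitem[EK]{EK} B.~Elias and M.~Khovanov, Diagrammatics for Soergel categories, \emph{Int. J. Math. Math. Sci.} (2010).

\bibitem[GHMN]{GHMN} E.~Gorsky, M.~Hogancamp, A.~Mellit and K.~Nakagane, Serre duality for Khovanov--Rozansky homology, \emph{Selecta Math.} 25 (2019).

\bibitem[GR]{GR} A.~Gu\'erin and F.~Roz, An action of the Witt algebra on Khovanov--Rozansky homology, preprint (2025).

\bibitem[Jo]{Jo} V.~F.~R.~Jones, Hecke algebra representations of braid groups and link polynomials, \emph{Ann. of Math.} 126 (1987).

\bibitem[Kh1]{KhHH} M.~Khovanov, Triply-graded link homology and Hochschild homology of Soergel bimodules, \emph{Internat. J. Math.} 18 (2007).

\bibitem[Kh2]{KhHopf} M.~Khovanov, Hopfological algebra and categorification at a root of unity: the first steps, \emph{J. Knot Theory Ramifications} 25 (2016).

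\bibitem[KR1]{KR1} M.~Khovanov and L.~Rozansky, Matrix factorizations and link homology, \emph{Fund. Math.} 199 (2008).

\bibitem[KR2]{KR2} M.~Khovanov and L.~Rozansky, Matrix factorizations and link homology II, \emph{Geom. Topol.} 12 (2008).

\bibitem[KR3]{KRWitt} M.~Khovanov and L.~Rozansky, Positive half of the Witt algebra acts on triply graded link homology, \emph{Quantum Topol.} 7 (2016).

\bibitem[KM]{KM} P.~Kronheimer and T.~Mrowka, Khovanov homology is an unknot-detector, \emph{Publ. Math. IH\'ES} 113 (2011).

\bibitem[MV]{MV} M.~Mackaay and P.~Vaz, The diagrammatic Soergel category and $sl(N)$-foams, for $N\ge4$, \emph{Int. J. Math. Math. Sci.} (2010).

\bibitem[MWW]{MWW} S.~Morrison, K.~Walker and P.~Wedrich, Invariants of 4-manifolds from Khovanov--Rozansky link homology, \emph{Geom. Topol.} 26 (2022).

\bibitem[PS]{PS} C.~Peskine and L.~Szpiro, Dimension projective finie et cohomologie locale, \emph{Publ. Math. IH\'ES} 42 (1973).

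\bibitem[QRSW1]{QRSW} Y.~Qi, L.-H.~Robert, J.~Sussan and E.~Wagner, A categorification of the colored Jones polynomial at a root of unity, arXiv:2111.13195.

\bibitem[QRSW2]{QRSW2} Y.~Qi, L.-H.~Robert, J.~Sussan and E.~Wagner, Symmetries of $\gl_N$-foams, arXiv:2212.10106.

\bibitem[QRSW3]{QRSW3} Y.~Qi, L.-H.~Robert, J.~Sussan and E.~Wagner, Symmetries of equivariant Khovanov--Rozansky homology, arXiv:2306.10729.

\bibitem[QRSW4]{QRSW4} Y.~Qi, L.-H.~Robert, J.~Sussan and E.~Wagner, Colored Khovanov homology theories at prime roots of unity, arXiv:2610.01122.

\bibitem[QS]{QS} Y.~Qi and J.~Sussan, On some $p$-differential graded link homologies, arXiv:2009.06498.

\bibitem[QR]{QR} H.~Queffelec and D.~Rose, The $\mathfrak{sl}_n$ foam 2-category: a combinatorial formulation of Khovanov--Rozansky homology via categorical skew Howe duality, \emph{Adv. Math.} 302 (2016).

\bibitem[QRS]{QRS} H.~Queffelec, D.~Rose and A.~Sartori, Annular evaluation and link homology, preprint (2018).

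\bibitem[Ra]{Ra} J.~Rasmussen, Some differentials on Khovanov--Rozansky homology, \emph{Geom. Topol.} 19 (2015).

\bibitem[Ri]{Ri} J.~Rickard, Derived categories and stable equivalence, \emph{J. Pure Appl. Algebra} 61 (1989).

\bibitem[RW1]{RW1} L.-H.~Robert and E.~Wagner, A closed formula for the evaluation of foams, \emph{Quantum Topol.} 11 (2020).

\bibitem[RW2]{RW2} L.-H.~Robert and E.~Wagner, Symmetric Khovanov--Rozansky link homologies, \emph{J. \'Ec. polytech. Math.} 7 (2020).

\end{thebibliography}
\end{document}
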